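# The structure of the algebra of multiple divisor sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bachmann–Kühn algebra of multiple $q$-zeta values is a free polynomial algebra. It is the tensor product of the ring of modular forms with the dual of the enveloping algebra of a Lie algebra. This Lie algebra has exactly one generator in weight 2 and one in each odd weight. Each cusp form gives two relations among the generators, and each Eisenstein series gives one. We prove the corresponding results for Okounkov's algebra and for multiple Eisenstein series, and deduce upper bounds close to the conjectured dimensions.

## 1. Introduction

Bachmann and Kühn [BK1] introduced the brackets
$$[s_1,\dots,s_l]=\sum_{\substack{u_1>\dots>u_l>0\\ v_1,\dots,v_l>0}}\ \prod_{i}\frac{v_i^{s_i-1}}{(s_i-1)!}\,q^{u_iv_i}\qquad(s_i\ge1).$$
Together with $1$ they span a $\mathbb Q$-algebra $\mathcal{MD}$, filtered by the weight $\sum s_i$. By [HMW], it equals the algebra $\mathcal Z_q$ of all multiple $q$-zeta values. The brackets with all $s_i\ge2$ span Okounkov's filtered algebra $\mathsf{qMZV}$. Both algebras contain the Eisenstein series $G_2,G_4,G_6$, and hence the ring $M=\mathbb Q[G_4,G_6]$ of modular forms. Let $S_k$ be the space of cusp forms of weight $k$, and put
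$$\mathsf M=\frac1{(1-x^4)(1-x^6)},\qquad \mathsf S=x^{12}\mathsf M=\sum_k\dim S_k\,x^k,\qquad \mathsf O=\frac{x^3}{1-x^2}.$$

### Conjectures and previous results

Bachmann–Kühn [BK2] and Okounkov [O] conjectured that the associated graded algebras have Hilbert series $1/p$ and $1/\bar p$, where
$$p=1-x-x^2-x^3+x^6+x^7+x^8+x^9=(1-x-x^2-\mathsf O+x\mathsf O+2\mathsf S)/\mathsf M,$$
$$\bar p=1-x^2-x^3-x^4-x^5+x^8+x^9+x^{10}+x^{11}+x^{12}=(1-x^2-\mathsf O+2\mathsf S)/\mathsf M.$$
(In [BK2] the filtration is defined by bi-brackets. We always use brackets.)

Behind these formulas lies a structural conjecture [BK2]: the algebra should be a free polynomial algebra, the tensor product of the quasimodular forms with the dual of an enveloping algebra. For the algebra $\mathcal E$ of multiple Eisenstein series, [BKM] predicts a Lie algebra with generators in weights $2,3,5,7,\dots$ and relations from cusp forms.

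The best previous results are the following.

- Bachmann and Kanno [BKa] proved that $\mathcal E$ is a graded $\mathfrak{sl}_2$-algebra isomorphic to $\operatorname{gr}\mathsf{qMZV}$.
- Yu [Y] found a modular transformation law for absolutely convergent multiple Eisenstein series. From it, Kina [Ki] obtained the upper bound $(\mathsf M-\mathsf S)/(1-x^2-\mathsf O)$ for the Hilbert series of $\mathcal E$.
- Bachmann and Burmester [BB] proved a tensor decomposition and constructed a coaction for the *formal* algebra, which is defined by generators and relations. They expect a coaction on $\mathcal E$ too. It is not known whether the formal and the actual algebras coincide.

### New results

**Theorem A.** *There is a positively graded Lie algebra $\mathfrak h$ over $\mathbb Q$, acting on $\operatorname{gr}\mathcal{MD}$ by derivations with ring of invariants $M$, such that*
$$\mathcal{MD}\ \cong\ \operatorname{gr}\mathcal{MD}\ \cong\ M\otimes U(\mathfrak h)^\vee .$$
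*The first map is an isomorphism of filtered algebras, and the second is an equivariant isomorphism of graded algebras. The Lie algebra $\mathfrak h$ is minimally generated by one element in each of the weights $1,2,3,5,7,9,\dots$.*

*The same holds for $\mathsf{qMZV}$, with a quotient $\bar{\mathfrak h}$ of $\mathfrak h$ minimally generated by one element in each of the weights $2,3,5,7,9,\dots$.*

In particular $\mathcal{MD}$, $\mathsf{qMZV}$ and $\mathcal E$ are free polynomial algebras over $\mathbb Q[G_2,G_4,G_6]$. Moreover $\mathcal E/(G_2,G_4,G_6)$ is a Hopf algebra coacting on $\mathcal E$.

**Theorem B.** *In each even weight $k\ge4$, a minimal presentation of $\mathfrak h$ has at least $1+2\dim S_k$ relations. A minimal presentation of $\bar{\mathfrak h}$ has at least $2\dim S_k$.*

Theorems A and B account for every term in the conjectured series.

**Theorem C.** *Coefficientwise,*
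$$\frac{\mathsf M}{1-x-x^2}\le\sum_k\dim\operatorname{gr}_k\mathcal{MD}\;x^k\le\frac1{p-x^{12}+x^{14}},$$
$$\frac{\mathsf M}{1-x^2-x^2\mathsf O}\le\sum_k\dim\operatorname{gr}_k\mathsf{qMZV}\;x^k\le\frac1{\bar p-x^{12}+x^{14}}.$$
*In weights $k\le12$ the conjectured dimensions are upper bounds.*

The exponential growth rates compare as follows.

| | lower bound | conjecture | upper bound | earlier upper bound |
|---|---|---|---|---|
| $\mathcal{MD}$ | 1.618 | 1.7664 | 1.7674 | 2 (trivial) |
| $\mathsf{qMZV}$ | 1.362 | 1.4795 | 1.4826 | 1.4902 [Ki] |

It follows that the lower bounds computed in [BK1] for the dimensions of the weight $\le k$ parts of $\mathcal{MD}$, $k\le11$, are exact. The generating series proposed there is false: it gives $\dim\operatorname{gr}_{12}\mathcal{MD}=717$, and our bound is $716$.

**Corollary D.** *The series $G_2,G_4,G_6$ and $(q\frac d{dq})^j[k]$, for odd $k\ge1$ and $j\ge0$, are algebraically independent over $\mathbb C$.*

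This answers a question in [BK2] and proves the freeness of the algebra of odd $q$-zeta values suggested in [O, §3.3].

**What is not proved.** The exact dimension conjectures remain open. We do not show that Theorem B gives all relations, and our count uses slightly less than all of their consequences. We also do not treat the parts of the conjecture of [BK2] about depth, or about a splitting stable under $q\frac d{dq}$.

**Method.** We regard the generating series of all brackets as a point of a pro-unipotent group. Its modular defect continues analytically across the positive real axis. A three-term equation then forces the defect into a subgroup $H$ with the predicted generators. The Zariski closure of the generating series turns out to be an $H$-torsor over $\operatorname{Spec}M$.

## 2. A pro-unipotent group

Let $\mathcal A=\mathbb C\langle\langle y_1,y_2,\dots\rangle\rangle$, where $y_k$ has weight $k$ and depth $1$. Write $\langle X,w\rangle$ for the coefficient of a word $w$. Let $c^W$ multiply the weight $k$ part by $c^k$. Limits and estimates are coefficientwise. An operator is *unipotent* if its difference from the identity raises weight. Put
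$$A(z)=1+\sum_{k\ge1}y_kz^{-k}.$$

Give $\mathcal A$ the coproduct for which $A(z)$ is group-like. Let $\mathcal G$ be the scheme of group-like elements and $\mathfrak g$ the space of primitive elements. The functions $\langle\cdot,w\rangle$ form a basis of the coordinate ring $\mathcal O$ of $\mathcal G$. This is the stuffle algebra, a graded polynomial algebra defined over $\mathbb Q$.

Let $\partial$ be the derivation with $\partial y_k=-(k-1)y_{k-1}$. It is also a coderivation. Call a series $B(z)$ *flat* if it is killed by $\nabla=d/dz-\partial$. The series $A(z)$ is flat. The flat power series are exactly the series $R(z):=e^{z\partial}R$ with $R\in\mathcal A$.

**Lemma 2.1 (Birkhoff factorization).** *Let $\mathcal T\subset\mathbb C((z))$ be a complement of $\mathbb C[[z]]$ that is closed under products and $d/dz$. Every series $B=1+\sum_{w\ne\emptyset}b_w(z)w$ factors uniquely as $B_{\mathcal T}B_+$. Here both factors have constant term $1$, and their other coefficients lie in $\mathcal T$ and in $\mathbb C[[z]]$ respectively. If $B$ is flat, or group-like, then so are the factors.*

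*Proof.* Solve for the coefficients by induction on the depth. If $B$ is flat, then $B_{\mathcal T}^{-1}\nabla B_{\mathcal T}=-(\nabla B_+)B_+^{-1}$ has coefficients in $\mathcal T\cap\mathbb C[[z]]=0$. The group-like case follows from uniqueness of the factorization in $\mathcal A\hat\otimes\mathcal A$. ∎

We call $B_{\mathcal T}$ the *$\mathcal T$-part* of $B$. For $R\in\mathcal A$ with constant term $1$, take $\mathcal T=z^{-1}\mathbb C[z^{-1}]$ and write
$$R(z)A(z)=\alpha_R(A(z))\,R^\dagger(z).\tag{2.1}$$
This defines $R^\dagger\in\mathcal A$ and a continuous algebra endomorphism $\alpha_R$. By flatness, $\alpha_R$ commutes with $\partial$.

Give $z$ weight $1$. Then all terms in (2.1) have nonnegative total weight, and the part of total weight $0$ is $A(z)$. So $\alpha_R$ is unipotent. Define
$$X\circ R=\alpha_R(X)\,R.$$
Applying $\alpha_R$ to (2.1) for $X$ gives
$$\alpha_{X\circ R}=\alpha_R\alpha_X,\qquad (X\circ R)^\dagger=\alpha_R(X^\dagger)R^\dagger.\tag{2.2}$$
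Hence $\circ$ makes the series with constant term $1$ into a pro-unipotent group over $\mathbb Q$. It has the automorphisms $c^W$ and the subgroup $\mathcal G$. This law is closely related to the guri product used in [BB].

The symbol $\log$ of a group element refers to $\circ$, and so do inverses in expressions formed with $\circ$. Two facts follow directly from (2.1):

- Each $\langle\cdot,y_k\rangle$ is a homomorphism $\mathcal G\to\mathbb C$.
- For any $\mathcal T$, the $\mathcal T$-part of $R(z)A(z)$ is $\alpha_R(A_{\mathcal T})$.

For $\psi\in\mathfrak g$, the linearization of (2.1) is $\psi(z)A=D_\psi A+A\psi^\dagger(z)$, where $D_\psi$ is a derivation. The Lie bracket of $\mathcal G$ is
$$\{\psi,\chi\}=D_\chi\psi-D_\psi\chi+[\psi,\chi].$$
If $\psi$ has depth at least $r$, then $D_\psi$ raises depth by at least $r$. If $\partial\psi=0$, then $\psi^\dagger=\psi$ and $D_\psi=\operatorname{ad}\psi$, so
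$$\{\psi,\chi\}=D_\chi\psi\qquad(\partial\psi=0).\tag{2.3}$$
Likewise $X\circ e^{cy_1}=e^{cy_1}X$.

In weights $1$ and $2$, the space $\mathfrak g$ is spanned by
$$\sigma_1=y_1,\qquad \delta=y_2-\tfrac12y_1^2 .$$
We have $\delta(z)=\delta-zy_1$, and $[\delta(z),A(z)]$ contains only negative powers of $z$. Hence
$$\delta^\dagger=\delta,\qquad D_\delta y_k=[\delta,y_k]-[y_1,y_{k+1}].\tag{2.4}$$

Finally, let $\iota$ be the anti-automorphism of $\mathcal A$ with $\iota y_k=(-1)^ky_k$. Let $\epsilon(R)$ be the concatenation inverse of $\iota R^\dagger$. Applying $\iota$ and $z\mapsto-z$ to (2.1) gives $\alpha_{\epsilon R}=\iota\alpha_R\iota$. By (2.2), $\epsilon$ is a graded group homomorphism. Its differential $\psi\mapsto-\iota\psi^\dagger$ fixes $\sigma_1$ and negates $\delta$.

## 3. The generators

We use the following telescoping identity several times. If $B_n=e^{c_ny_1}(1+\eta_n)$ and $L_n=c_1+\dots+c_n$, then
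$$e^{-L_Ny_1}B_N\cdots B_1=E_N\cdots E_1,\qquad E_n=1+e^{-L_{n-1}y_1}\eta_ne^{L_{n-1}y_1}.\tag{3.1}$$
The right side converges absolutely when $\eta_n=O(n^{-2})$ and $L_n=O(\log(n+1))$.

So, with $h_N=\sum_{n\le N}1/n$, we may define
$$Z_\omega(z)=\lim_{N\to\infty}e^{-h_Ny_1/\omega}A(z+N\omega)\cdots A(z+\omega)\qquad(\omega\in\mathbb C^\times).$$
This series is flat and group-like. Its value at $0$ is $Z_\omega=\omega^{-W}Z_1$, and $Z_1$ is the generating series of stuffle-regularized multiple zeta values. Put
$$J_\omega=Z_\omega^{-1}\circ Z_{-\omega}.$$
Since $J_{-\omega}$ is inverse to $J_\omega$, and $\langle Z_1,y_1\rangle=0$, we have
$$\log J_\omega=\sum_{k\ge3\text{ odd}}\omega^{-k}\sigma_k,\qquad \langle\sigma_k,y_k\rangle=-2\zeta(k),$$
with $\sigma_k\in\mathfrak g$ of weight $k$.

**Definition.** Let $\mathfrak h$ be the Lie algebra generated by $\delta,\sigma_1,\sigma_3,\sigma_5,\dots$ under $\{\,,\}$. Let $H\subset\mathcal G$ be the corresponding closed subgroup.

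For now $\mathfrak h$ is a complex Lie algebra. The characters $\langle\cdot,y_k\rangle$ show that its generating set is minimal.

**Lemma 3.1.** *For every odd $k$ we have $D_{\sigma_k}y_1=0$ and $\epsilon(\sigma_k)=\sigma_k$. Consequently $\{\sigma_1,\sigma_k\}=0$, and $\mathfrak h$ has an automorphism that negates $\delta$ and fixes all $\sigma_k$.*

*Proof.* Consider Birkhoff's connection matrix
$$\Pi(z)=Z_1(z)A(z)(\iota Z_1)(z)=\lim_{N\to\infty} e^{-h_Ny_1}A(z+N)\cdots A(z-N)e^{h_Ny_1}.$$
It is $1$-periodic, with poles only at the integers. For $|\operatorname{Re}z|\le1$ and $|z|\to\infty$, identity (3.1) with $c_n=1/(z+n)$ gives
$$Z_1(z)=e^{\gamma(z)y_1}\bigl(1+O(|z|^{-1/2})\bigr),\qquad \gamma(z)=\sum_{n\ge1}\Bigl(\frac1{z+n}-\frac1n\Bigr)=O(\log|z|).$$
Since $\gamma(z)-\gamma(-z)=\pi\cot\pi z-1/z$, we get $\Pi(\pm i\infty)=e^{\mp\pi iy_1}$. The series
$$\tilde\Pi(z)=(-1)^W\Pi(-z)=Z_{-1}(z)A(z)(\iota Z_{-1})(z)$$
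has the same limits.

Write $J=J_1$, so that $Z_{-1}=\alpha_J(Z_1)J$. By (2.1),
$$\alpha_J(\Pi(z))^{-1}\tilde\Pi(z)=\bigl(\alpha_J(\iota Z_1)(z)\bigr)^{-1}J^\dagger(z)\,(\iota Z_{-1})(z).$$
This function is periodic and holomorphic at $0$, hence entire. It is bounded, so it is constant. Comparing its two limits gives $e^{2\pi i\alpha_J(y_1)}=e^{2\pi iy_1}$. Therefore $\alpha_J(y_1)=y_1$, and the constant is $1$.

Thus $\alpha_J(\iota Z_1)=J^\dagger\,\iota Z_{-1}$. Applying $\iota$ gives $Z_{-1}=Z_1\circ\epsilon(J)$, so $\epsilon(J)=J$. Now take logarithms and homogeneous components, and use (2.3). ∎

By Lemma 3.1 and (2.4), right multiplication by $H$ preserves the two-sided ideal $(y_1)$. Hence $H$ acts on $\mathcal A/(y_1)$. Let $\bar H$ be the image of this action and $\bar{\mathfrak h}$ its Lie algebra.

Since $\partial$ preserves $(y_1)$, equation (2.1) shows that an element $h\equiv1\pmod{y_1}$ of $H$ acts trivially. So $\bar{\mathfrak h}$ is simply the reduction of $\mathfrak h$ modulo $y_1$. It is minimally generated by $\delta,\sigma_3,\sigma_5,\dots$.

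## 4. The generating series and its modular defect

### 4.1. Definitions

Put
$$\theta_\omega(z)=\frac{2\pi i/\omega}{1-e^{-2\pi iz/\omega}},\qquad \mathcal T_\omega=\theta_\omega\mathbb C[\theta_\omega].$$
The space $\mathcal T_\omega$ consists of the $\omega$-periodic meromorphic functions with poles only in $\mathbb Z\omega$ that tend to $0$ as $\operatorname{Im}(z/\omega)\to+\infty$ and are bounded as $\operatorname{Im}(z/\omega)\to-\infty$.

Let $P_\omega$ be the $\mathcal T_\omega$-part of $A$. Then $P_\omega(z)=\omega^{-W}P_1(z/\omega)$. The total weight argument of §2 shows that
$$P_\omega=1+\sum_{k\ge1}p_k(\omega)\theta_\omega^k,$$
where $p_k(\omega)-y_k$ has weight greater than $k$. By homogeneity, its coefficients are polynomials in $1/\omega$ without constant term.

For a lattice $\Lambda=\mathbb Z\omega+\mathbb Z\mu$ with $\operatorname{Im}(\mu/\omega)>0$, define elements of $\mathcal G$ by
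$$g_{\Lambda,\omega}=\cdots P_\omega(3\mu)P_\omega(2\mu)P_\omega(\mu),\qquad \Phi^\pm_{\Lambda,\omega}=g_{\Lambda,\omega}\circ Z_{\pm\omega}.$$
They depend only on $(\Lambda,\omega)$, and scaling this pair by $c$ acts on them by $c^{-W}$. For $\tau$ in the upper half-plane $\mathbb H$, write $\Phi^\pm(\tau)=\Phi^\pm_{\mathbb Z+\mathbb Z\tau,1}$ and $q=e^{2\pi i\tau}$.

*Relation to brackets.* For $\omega_0=-2\pi i$, the space $\mathcal T_{\omega_0}$ has the basis
$$\sum_{v\ge1}\frac{v^{k-1}}{(k-1)!}e^{-vz}=z^{-k}+O(1)\qquad(k\ge1),$$
and these functions have rational Laurent coefficients. Let $\beta(y_k)$ be the coefficient of the $k$-th one in $P_{\omega_0}$. This defines a unipotent automorphism $\beta$ over $\mathbb Q$, and
$$g_{\omega_0(\mathbb Z+\mathbb Z\tau),\,\omega_0}=\beta(B(q)),\qquad B(q)=\sum[s_1,\dots,s_l]\,y_{s_1}\cdots y_{s_l}.\tag{4.1}$$
So $\omega_0^{-W}\Phi^\pm(\tau)$ is obtained from $B(q)$ by a unipotent linear operator independent of $\tau$.

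Modulo $y_1$, the $\mathcal T_\omega$-part of $Z_\omega(z)A(z)$ is $\prod_{n\in\mathbb Z}A(z+n\omega)$, ordered by decreasing $n$. Hence $\Phi^+(\tau)$ modulo $y_1$ is the generating series of multiple Eisenstein series. This product tends to $1$ in both directions, so it involves only the basis elements with $k\ge2$. Therefore $\omega_0^{-W}\Phi^+(\tau)\bmod y_1$ is a unipotent transform of $B(q)\bmod y_1$.

*The defect.* For a basis of $\Lambda$ with $\operatorname{Im}(\omega_2/\omega_1)>0$, put
$$F(\omega_1,\omega_2)=g_{\Lambda,\omega_1}^{-1}\circ g_{\Lambda,\omega_2},\qquad \Psi(\omega_1,\omega_2)=Z_{-\omega_1}^{-1}\circ F(\omega_1,\omega_2)\circ Z_{\omega_2}.$$
With $\omega_3=\omega_1+\omega_2$, the definitions give
$$\Phi^+_{\Lambda,\omega_2}=\Phi^-_{\Lambda,\omega_1}\circ\Psi(\omega_1,\omega_2)=\Phi^+_{\Lambda,\omega_1}\circ J_{\omega_1}\circ\Psi(\omega_1,\omega_2),\tag{4.2}$$
$$F(\omega_1,\omega_2)=F(\omega_1,\omega_3)\circ F(\omega_3,\omega_2),\qquad \Psi(\omega_1,\omega_2)=\Psi(\omega_1,\omega_3)\circ J_{\omega_3}\circ\Psi(\omega_3,\omega_2).\tag{4.3}$$
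We have $\langle\Phi^+(\tau),y_k\rangle=\zeta(k)+(-2\pi i)^k[k]$, with $\zeta(1)$ read as $0$. The classical transformation law of $G_2$ therefore gives
$$\langle\Psi(\omega_1,\omega_2),y_2\rangle=-\frac{\pi i}{\omega_1\omega_2}.\tag{4.4}$$

### 4.2. Continuation across the real axis

Let $\Omega=\{\tau\neq0:|\arg\tau|<\pi/3\}$ and $\kappa=|\tau|+|\tau|^{-1}$.

**Proposition 4.1.** *The function $F(1,\tau)$ continues holomorphically to $\mathbb H\cup\Omega$. On $\Omega$, each coefficient is bounded by a constant times a power of $\kappa$.*

The proof constructs a noncommutative double sine function. Similar integrals occur in [KT].

*Proof.* **Step 1: a difference equation.** For $\tau\in\Omega$ consider the strips
$$U_0=\{-\operatorname{Re}\tau<\operatorname{Re}z<0\},\qquad U_1=\{-\operatorname{Re}\tau<\operatorname{Re}z<1\}.$$
Call a holomorphic function $f(\tau,z)$ *tame* on $U_i$ if, for some $C,c>0$,
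$$|f(\tau,z)|\le C\bigl(\kappa(1+|z|)/d\bigr)^Ce^{-c\max(\operatorname{Im}z,0)/\kappa},\qquad d=\min(1,\operatorname{dist}(z,\partial U_i)).$$
Sums and products of tame functions are tame. A function tame on $U_1$ is tame on $U_0$.

On $U_0$ we have $\operatorname{dist}(z,\mathbb Z\tau)\ge d$. We also have $\operatorname{Im}(z/\tau)\ge\operatorname{Im}z/(2|\tau|)-1$ when $\operatorname{Im}z\ge0$. So $\theta_\tau$, and hence every coefficient of $P_\tau-1$, is tame on $U_0$.

For $f$ tame on $U_0$ and $z\in U_1$, set
$$\Sigma f(z)=\int_{b+i\infty}^{b-i\infty}\frac{f(w)\,dw}{1-e^{2\pi i(w-z)}},\qquad b\in(-\operatorname{Re}\tau,0)\cap(\operatorname{Re}z-1,\operatorname{Re}z).$$
The integral is independent of $b$ and holomorphic in $(\tau,z)$. The allowed interval for $b$ has length at least $d/(2\kappa)$. At its midpoint the kernel is
$$O\bigl((\kappa/d)\,e^{-2\pi\max(\operatorname{Im}(z-w),0)}\bigr).$$
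It follows that $\Sigma f$ is tame on $U_1$. The operator $\Sigma$ commutes with $d/dz$. The residue theorem gives $\Sigma f(z+1)-\Sigma f(z)=f(z)$ on $U_0$.

Put $X_0=1$, $X_{r+1}=\Sigma(X_r(P_\tau-1))$ and $X=\sum_rX_r$. This sum is finite in each weight. The series $X$ is flat, $X-1$ is tame on $U_1$, and
$$X(z+1)=X(z)P_\tau(z).$$
Use this equation to continue $X$ meromorphically to $\mathbb C$.

**Step 2: a second difference equation.** Since $P_\tau$ is $\tau$-periodic, the function
$$P'(z):=X(z)X(z-\tau)^{-1}=X(z)P_\tau(z)X(z+1-\tau)^{-1}$$
is $1$-periodic. The first expression shows that it is holomorphic for $0<\operatorname{Re}z<1$. The second shows that its only pole on the line $\operatorname{Re}z=0$ is at $0$.

By tameness, $P'$ tends to $1$ at $+i\infty$. It grows at most polynomially at $-i\infty$, so by periodicity it is bounded there. The second expression now shows that $P'$ is the $\mathcal T_1$-part of $X(z)A(z)$. That is, $P'=\alpha_{X(0)}(P_1)$.

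**Step 3: identification.** Let $\tau\in\Omega\cap\mathbb H$. The two difference equations give
$$P'(m\tau)\cdots P'(\tau)X(0)=X(m\tau)=X(m\tau-n)P_\tau(-n)\cdots P_\tau(-1).$$
Let $m\to\infty$, choosing $n$ so that $m\tau-n$ stays in a closed substrip of $U_1$. Then $X(m\tau-n)\to1$, and we obtain $g_{\Lambda,1}\circ X(0)=g_{\Lambda,\tau}$. So $X(0)$ is the required continuation, and tameness gives the bound. ∎

By homogeneity, $F$ and $\Psi$ are now defined whenever $\omega_2/\omega_1\in\mathbb H\cup\Omega$. They take values in $\mathcal G$ and satisfy (4.3) and (4.4) there.

### 4.3. Asymptotics

**Lemma 4.2.** *Fix $\mu$, and let $\omega\to\infty$ along a ray with $\operatorname{Im}(\mu/\omega)>0$. Put $g=g_{\mathbb Z\omega+\mathbb Z\mu,\omega}$ and $L=\langle g,y_1\rangle$. Then $g\circ e^{-Ly_1}\to Z_\mu$, and $L=\mu^{-1}\log|\omega|+O(1)$.*

*Proof.* Let $c_n=\theta_\omega(n\mu)$. Then $|c_n|\le Cn^{-1}e^{-cn/|\omega|}$. For $n\le|\omega|$ we also have $c_n=1/(n\mu)+O(1/|\omega|)$. This gives the estimate for $L=\sum c_n$.

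Moreover,
$$P_\omega(n\mu)=e^{c_ny_1}(1+\eta_n),\qquad \eta_n=O\bigl(|c_n|^2+|c_n/\omega|\bigr)=O(n^{-2}),$$
uniformly in $\omega$. For fixed $n$ we have $P_\omega(n\mu)\to A(n\mu)$. Apply dominated convergence in (3.1). ∎

We say that a holomorphic function on $\Omega$ *has an expansion* if, as $t\to\infty$ in $\Omega$, it is asymptotic to an element of $\mathbb C[\log t][[1/t]]$. Its *leading term* is the coefficient of $t^0$. Such functions form a ring stable under $t\mapsto t+1$. The expansion is determined by the values on any sequence tending to $\infty$.

**Proposition 4.3.** *Both $\Psi(1,t)$ and $\Psi(t,1)$ have expansions. Each has a leading term of the form $e^{(c-\log t)y_1}$ with $c\in\mathbb C$.*

*Proof.* We first show, by induction on the weight of $w$, that $f(t)=\langle F(1,t),w\rangle$ has an expansion. By (4.3),
$$F(1,t)=F(1,t+1)\circ t^{-W}F(1+1/t,1).$$
The last factor is holomorphic at $t=\infty$, with value $1$. By induction, $f(t)-f(t+1)$ has an expansion with leading term zero.

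Fix $m$. Integrating terms successively, we find $f_m\in\mathbb C[\log t,1/t]$ such that $r=f-f_m$ satisfies
$$r(t)-r(t+1)=O(|t|^{-m-3/2}).$$
Then $Q(t)=\lim_nr(t+n)$ exists, and $r-Q=O(|t|^{-m-1/2})$. The function $Q$ is periodic, so it extends to an entire function. By Proposition 4.1 it has polynomial growth, so it is constant. Thus $f$ has an expansion.

Along a ray in $\Omega\cap\mathbb H$, the series $g_{\mathbb Z+\mathbb Zt,1}-1$ is exponentially small. Lemma 4.2 with $\mu=-1$ therefore shows that the leading term of $F(1,t)$ is $Z_{-1}\circ e^{(c-\log t)y_1}$. Since $Z_t=1+O(1/t)$, the claim for $\Psi(1,t)$ follows.

For $\Psi(t,1)$, argue in the same way with $F(t,1)=F(t,t+1)\circ F(t+1,1)$, a ray in the lower half-plane, and $\mu=1$. ∎

## 5. The structure theorem

The next lemma is in the spirit of the theory of period functions [LZ].

**Lemma 5.1.** *Let $\Delta$ be a continuous function on $\mathbb R_{>0}^2$, homogeneous of degree $-k$ with $k\ge3$. Suppose that*
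$$\Delta(x,y)=\Delta(x,x+y)+\Delta(x+y,y),$$
*and that $\Delta(1,t)$ and $\Delta(t,1)$ tend to $0$ as $t\to\infty$. Then $\Delta=0$.*

*Proof.* For $y\ge x$ we have
$$\Delta(x,y)=\sum_{n\ge0}\Delta(y+(n+1)x,\,y+nx)=O(x^{-1}y^{1-k}).$$
With the symmetric estimate, this gives $|\Delta(x,y)|\le C/\bigl(xy(x+y)^{k-2}\bigr)$ everywhere.

Apply the functional equation $n$ times. This writes $\Delta(x,y)$ as a sum over $2^n$ pairs $(x',y')$. These pairs satisfy $\sum1/(x'y')=1/(xy)$ and $x'+y'\ge n\min(x,y)$. Let $n\to\infty$. ∎

**Proposition 5.2.** *The defect $\Psi$ takes values in $H$.*

*Proof.* We show by induction on $k$ that the weight $k$ component of $\log\Psi$ lies in $\mathfrak h$. For $k\le2$ we have $\mathfrak h_k=\mathfrak g_k$.

Let $k\ge3$, and let $\ell$ be a linear form on $\mathfrak g_k$ that vanishes on $\mathfrak h_k$. By (4.3), the Baker–Campbell–Hausdorff formula and induction, $\ell(\log\Psi)$ satisfies the functional equation of Lemma 5.1. By Proposition 4.3 it satisfies the limit conditions. So it vanishes for positive real arguments, and hence everywhere. ∎

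For $h\in\mathcal G$ and $f\in\mathcal O$, put $(h^*f)(X)=f(X\circ h)$. For $\psi\in\mathfrak g$, let $\psi^*$ be the corresponding derivation. Let $I^\pm\subset\mathcal O$ be the ideal of functions vanishing at $\Phi^\pm(\tau)$ for all $\tau\in\mathbb H$.

**Proposition 5.3.** *The ideals $I^+$ and $I^-$ are equal. This ideal $I$ is graded and stable under $H$.*

The limit used below is the one used in [BKa] to prove that $\mathcal E$ is graded.

*Proof.* For a subspace $N\subset\mathcal O$, let $\operatorname{in}N$ be the span of the top-weight components of its elements. The spaces $N$ and $\operatorname{in}N$ have the same dimension in weights $\le k$, for every $k$. Transposes of unipotent operators do not change $\operatorname{in}N$. Since $\Phi^-=\Phi^+\circ J_1$, we have $\operatorname{in}I^+=\operatorname{in}I^-$.

Fix $\tau$. For large integers $n$, (4.2) gives
$$\Phi^+(-1/t)=t^W\bigl(\Phi^-(\tau)\circ\Psi(1,t)\bigr)\qquad(t=n+\tau),\tag{5.1}$$
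$$\Phi^-(1/t)=t^W\bigl(\Phi^+(\tau)\circ\Psi(t,1)^{-1}\bigr)\qquad(t=n-\tau).\tag{5.2}$$
Let $f\in I^+$ have top component $f_k$. Apply $t^{-k}f$ to (5.1) and take the leading term. We find that $f_k(\Phi^-(\tau)\circ e^{(c-\log t)y_1})$ vanishes as a polynomial in $\log t$. Hence $f_k\in I^-$.

So $\operatorname{in}I^+\subset I^-$, and equality follows by comparing dimensions. In the same way, (5.2) gives $\operatorname{in}I^-=I^+$. Thus $I=I^+=I^-$ is graded and stable under $J_1^*$. Taking the logarithm and its homogeneous components shows that $\sigma_k^*I\subset I$ for $k\ge3$.

Now let $f\in I$ be homogeneous. By (5.1), $f(\Phi^-(\tau)\circ\Psi(1,t))$ has expansion zero for every $\tau$. So $I$ is preserved by the expansion of $\Psi(1,t)^*$, and hence by the homogeneous components of its logarithm. By Proposition 4.3 and (4.4), the first two components are nonzero multiples of $\sigma_1^*$ and $\delta^*$. ∎

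### Proof of Theorem A

*Product decomposition.* Choose a graded complement $\mathfrak c$ of $\mathfrak h$ in $\mathfrak g$, and consider
$$\mathfrak c\times H\to\mathcal G,\qquad(c,h)\mapsto e^c\circ h.$$
This is a graded map of positively graded affine spaces, and it is an isomorphism on tangent spaces at the origin. So it is an isomorphism. It is $H$-equivariant, and an $H$-stable closed subscheme of $\mathfrak c\times H$ is a product with $H$. By Proposition 5.3,
$$\mathcal O/I\cong(\mathcal O/I)^H\otimes\mathcal O(H).$$

*Invariants.* Identify $f\in\mathcal O/I$ with the function $f(\tau)=f(\Phi^+(\tau))$. This function is periodic and holomorphic at $q=0$. If $f$ is $H$-invariant of weight $k$, then (4.2) and Proposition 5.2 give $f(-1/\tau)=\tau^kf(\tau)$. So $f$ is a modular form.

Conversely, the characters $\langle\cdot,y_4\rangle$ and $\langle\cdot,y_6\rangle$ vanish on the generators of $\mathfrak h$. So they are invariant, and they give nonzero multiples of $G_4$ and $G_6$. Hence $(\mathcal O/I)^H=M\otimes\mathbb C$.

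*Rationality.* Let $I_B\subset\mathcal O$ be the space of linear relations among the brackets. It is defined over $\mathbb Q$. By (4.1), $I=\operatorname{in}I=\operatorname{in}I_B$, so $I$ is defined over $\mathbb Q$.

Evaluation at $\beta(B(q))$ is a ring homomorphism $\mathcal O_{\mathbb Q}\to\mathcal{MD}$ that is onto in each step of the filtration. Hence $\mathcal O_{\mathbb Q}/I_{\mathbb Q}=\operatorname{gr}\mathcal{MD}$.

By the decomposition above, the ideal of $H$ is generated by $I$, $\langle\cdot,y_4\rangle$ and $\langle\cdot,y_6\rangle$. So $H$ is defined over $\mathbb Q$. Choosing $\mathfrak c$ over $\mathbb Q$ gives
$$\operatorname{gr}\mathcal{MD}\cong M\otimes\mathcal O(H_{\mathbb Q})=M\otimes U(\mathfrak h_{\mathbb Q})^\vee.$$
The weights of a minimal generating set do not change under extension of scalars.

The right side is a polynomial algebra, and we may include the classes of $G_2,G_4,G_6$ among its generators. Lifting homogeneous generators to $\mathcal{MD}$ gives a filtered isomorphism $\operatorname{gr}\mathcal{MD}\cong\mathcal{MD}$.

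*Okounkov's algebra.* Let $\bar{\mathcal O}\subset\mathcal O$ be spanned by the coefficients of the words without $y_1$. It is the coordinate ring of the group-like elements of $\mathcal A/(y_1)$. The ideal $\bar I=I\cap\bar{\mathcal O}$ is graded and $\bar H$-stable. By §4.1 it equals $\operatorname{in}(I_B\cap\bar{\mathcal O})$, so $\bar{\mathcal O}_{\mathbb Q}/\bar I_{\mathbb Q}=\operatorname{gr}\mathsf{qMZV}$.

By §3, $\bar{\mathfrak h}$ embeds in the tangent space at $1$. So the same product decomposition applies, and the invariants are again $M$. ∎

The quotient of $\mathcal E$ by $(G_2,G_4,G_6)$ is the coordinate ring of the subgroup $\ker\langle\cdot,y_2\rangle$ of $\bar H$. This gives the Hopf algebra and the coaction mentioned in §1.

### Proof of Corollary D

By [BK1], the operator $D=d/d\tau$ acts on $\mathcal O/I=\mathcal{MD}\otimes\mathbb C$ and raises weight by at most $2$. Write $D=\sum_{i\le2}D_i$, with $D_i$ of degree $i$.

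Put $s=\tau+n$ and let $n\to\pm\infty$. Equations (5.1) and (5.2) say that $f(-1/s)=(N_\pm^*(\pm s)^Wf)(\tau)$, where
$$N_+=J_1\circ\Psi(1,s),\qquad N_-=\Psi(-s,1)^{-1}\circ J_{-s}^{-1}.$$
Expansions may be differentiated in smaller sectors. Differentiating in $\tau$ gives the identity of expansions
$$N_\pm^*\sum_i(\pm s)^{i-2}D_i=DN_\pm^*+\frac{d}{ds}N_\pm^*+\frac1sN_\pm^*W.$$
The leading term for $N_-$ shows that $D=D_2$ and that $D$ commutes with $\sigma_1^*$. The leading term for $N_+$ then shows that $D$ commutes with $J_1^*$, and hence with all $\sigma_k^*$. By (4.4), the component of degree $0$ gives $-\pi i[\delta^*,D]=W$.

Let $\phi_k=\langle\Phi^+,y_k\rangle$ with $k$ odd. Then $\delta^*\phi_k=0$. For $j\ge1$, the function $\delta^*D^j\phi_k$ is a nonzero multiple of $D^{j-1}\phi_k$. Consequently the derivation $(\operatorname{ad}\delta^*)^i\sigma_l^*$ sends $D^j\phi_k$ to a nonzero constant if $(l,i)=(k,j)$, and to $0$ otherwise. It also kills the algebraically independent series $G_2,G_4,G_6$. Applying these derivations to a polynomial relation of minimal degree proves the corollary. ∎

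## 6. Relations from cusp forms

We work over $\mathbb C$. Let $\mathfrak f$ be the free Lie algebra on $d,e_1,e_3,\dots$. Let $\mathfrak r$ be the kernel of the map to $\mathfrak h$ given by $d\mapsto\delta$ and $e_k\mapsto\sigma_k$. The ideal $\mathfrak f'$ generated by the $e_k$ is free on the elements $e_{k,j}=(\operatorname{ad}d)^je_k$.

Let $\mathfrak q$ be the quotient of $\mathfrak f$ by the ideal generated by $e_1$ and $[\mathfrak f',[\mathfrak f',\mathfrak f']]$. Then
$$\mathfrak q=\mathbb Cd\oplus V\oplus{\textstyle\bigwedge^2}V,\qquad V=\operatorname{span}\{e_{k,j}:k\ge3\}.$$
Let $\mathfrak r_{\mathfrak q}$ be the image of $\mathfrak r$ in $\mathfrak q$.

For a vector $\lambda=m\omega_1+n\omega_2$, regarded as the pair $(m,n)$, put
$$u(\lambda)=-\frac{\pi in}{\omega_1\lambda},\qquad \sigma(\lambda)=\sum_{k\ge3\text{ odd}}\ \sum_{j\ge0}\lambda^{-k}\frac{u(\lambda)^j}{j!}e_{k,j}.$$
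Normalize the determinant by $\det(\omega_1,\omega_2)=1$. Then
$$u(\mu)-u(\lambda)=-\pi i\,\frac{\det(\lambda,\mu)}{\lambda\mu}.\tag{6.1}$$

**Proposition 6.1.** *For $(\omega_1,\omega_2)=(1,\tau)$ with $\tau\in\mathbb H$, every homogeneous component of*
$$\rho(\tau)=\sum_{\substack{\lambda,\mu\ \mathrm{primitive}\\ \det(\lambda,\mu)>0}}[\sigma(\lambda),\sigma(\mu)]$$
*lies in $\mathfrak r_{\mathfrak q}$.*

*Proof.* In the pro-unipotent group of $\mathfrak q$, define
$$\tilde\Psi(\omega_1,\omega_2)=e^{-u(\omega_1)d}\Bigl(\prod_\lambda e^{\sigma(\lambda)}\Bigr)e^{u(\omega_2)d}.$$
The product runs over coprime $m,n>0$, ordered by increasing $n/m$. Since $u$ is bounded and $k\ge3$, it converges absolutely and locally uniformly for $\omega_2/\omega_1\in\mathbb H\cup\Omega$.

Adding a constant to $u$ does not change $\tilde\Psi$. By (6.1), an oriented change of basis only adds a constant to $u$. So splitting the product at $\omega_1+\omega_2$ shows that $\tilde\Psi$ satisfies (4.3), with $J_\lambda$ replaced by $\exp\sum_k\lambda^{-k}e_k$.

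The weight $2$ part of $\tilde\Psi$ agrees with (4.4). Also $\tilde\Psi(1,t)$ and $\tilde\Psi(t,1)$ tend to $1$ as $t\to+\infty$, because $|u|\le\pi/t$ in both cases.

It follows that $\Psi$ and $\tilde\Psi$ have the same image in the group of $\mathfrak q/\mathfrak r_{\mathfrak q}$. Indeed, in the first weight where their logarithms differed, the difference would satisfy the hypotheses of Lemma 5.1.

Now apply (4.2) to the four bases $(1,\tau)$, $(\tau,-1)$, $(-1,-\tau)$, $(-\tau,1)$. The product of the four elements $J_{\omega_1}\circ\Psi(\omega_1,\omega_2)$ is $1$. So the product of $e^{\sigma(\lambda)}$ over all primitive vectors, in counterclockwise order, is trivial modulo $\mathfrak r_{\mathfrak q}$. Since $\sigma(-\lambda)=-\sigma(\lambda)$, its logarithm is
$$\tfrac12\sum_{\lambda<\mu}[\sigma(\lambda),\sigma(\mu)]=\tfrac14\rho(\tau).\qquad∎$$

For odd $a,b\ge3$ and $n\in\{0,1\}$, put
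$$E^n_{a,b}(\tau)=\sum_{\substack{\lambda,\mu\ \mathrm{primitive}\\ \det(\lambda,\mu)>0}}\frac{\det(\lambda,\mu)^n}{\lambda^{a+n}\mu^{b+n}}.$$
These are double Eisenstein series in the sense of [DO]. The substitution $(\lambda,\mu)\mapsto(\mu,-\lambda)$ shows that $E^0_{a,b}$ is antisymmetric in $a,b$ and that $E^1_{a,b}$ is symmetric.

**Lemma 6.2.** *For each $n\in\{0,1\}$, the functions $E^n_{a,b}$ with $a+b+2n=K$ span $S_K$.*

A closely related argument for $n=0$ appears in [Ki].

*Proof.* We use two classical facts from [KZ, §1].

1. For $2\le s\le K-2$, the series $C_s=\sum_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\tau^{-s}|_K\gamma$ is a cusp form. Its Petersson product with $f\in S_K$ is $c_sL(f,s)$, where $c_s\ne0$ does not depend on $f$.
2. (Eichler–Shimura.) A cusp form vanishes if its odd period polynomial vanishes, or if its even period polynomial is a multiple of $X^{K-2}-1$.

Summing over all nonzero vectors and grouping by determinant gives
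$$\zeta(a)\zeta(b)E^n_{a,b}=\sum_{N\ge1}N^{n+1-K}\,T_NC_{b+n}.$$
So the Petersson product of $E^n_{a,b}$ with a normalized eigenform $f$ equals $L(f,K-1-n)L(f,b+n)$, up to a nonzero factor independent of $f$. The first $L$-value is a convergent Euler product, so it is nonzero. It therefore suffices to show that a cusp form $h$ vanishes if $L(h,b+n)=0$ for all the allowed $b$.

For $n=0$ these are the values at $3,5,\dots,K-3$. Then the even period polynomial of $h$ is a multiple of $X^{K-2}-1$, so $h=0$.

For $n=1$ they are the values at $4,6,\dots,K-4$. Then the odd period polynomial is $c(X^{K-3}+X)$. The three-term period relation forces every odd period polynomial to vanish at $X=1$. So $c=0$ and $h=0$. ∎

Let $V_0$ be the span of the $e_k$ with $k\ge3$. View $\bigwedge^2V$ inside $V\otimes V$, and define $\xi:\bigwedge^2V\to(V_0\otimes V_0)[v]$ by
$$\xi(e_{a,i}\otimes e_{b,j})=\begin{cases}v^j\,e_a\otimes e_b,&i=0,\\0,&i>0.\end{cases}$$
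Then $\xi([d,r])=v\,\xi(r)$. Let $\xi_0$ be the constant term of $\xi$; it is an antisymmetric tensor. Let $\xi_1$ be the symmetric part of the coefficient of $v$. Using (6.1), we find
$$\xi_0(\rho)=2\sum_{a,b}E^0_{a,b}\,e_a\otimes e_b,\qquad \xi_1(\rho)=-\pi i\sum_{a,b}E^1_{a,b}\,e_a\otimes e_b.$$

By Lemma 3.1, $\mathfrak r$ is stable under $d\mapsto-d$. So the parts of $\rho(\tau)$ that are even and odd in $d$ are *separately* relations. This is why each cusp form counts twice. Letting $\tau$ vary and using Lemma 6.2, we obtain the following.

**Proposition 6.3.** *In each even weight $K$, the space $\mathfrak r_{\mathfrak q}$ contains subspaces $R_K^+$ and $R_K^-$, each of dimension $\dim S_K$. The space $R_K^+$ is even in $d$, and $\xi_0$ is injective on it. The space $R_K^-$ is odd in $d$, and $\xi_1$ is injective on it.*

### Proof of Theorem B

For $k\ge3$, (2.4) gives $\{\delta,\sigma_k\}\equiv D_{\sigma_k}y_2$ modulo $y_1$. The depth $2$ part of this element is
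$$-2\zeta(k)\sum_{j=0}^{k-2}(-1)^j\binom{k-1}j[y_{k-j},y_{2+j}].\tag{6.2}$$
In it, $y_ky_2$ has coefficient $-2k\zeta(k)\ne0$. Brackets of three or more generators have depth at least $3$. Hence no relation contains a linear term $e_{k,0}$ or $e_{k,1}$ with $k\ge3$.

It follows that $\xi_0$ and $\xi_1$ vanish on $[\mathfrak f',\mathfrak r]$. They also vanish on $[d,\mathfrak r]$, because $\xi([d,r])=v\,\xi(r)$ and $\xi_0(r)$ is antisymmetric. So Proposition 6.3 gives $2\dim S_K$ independent classes in $\mathfrak r/[\mathfrak f,\mathfrak r]$. The same argument applies to $\bar{\mathfrak h}$.

For $\mathfrak h$, Lemma 3.1 gives the further relation $[e_1,e_{K-1}]$. It is killed by $\xi_0$ and $\xi_1$. It does not lie in $[\mathfrak f,\mathfrak r]\subset[\mathfrak f,[\mathfrak f,\mathfrak f]]$. ∎

## 7. Proof of Theorem C

By Theorem A, it suffices to bound the Hilbert series of $U(\mathfrak h)$ and $U(\bar{\mathfrak h})$, and then multiply by $\mathsf M$.

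### Upper bounds

We find relations whose leading words do not overlap, as in [An]. Let $\mathfrak h'$ be the image of $\mathfrak f'$. As a graded vector space, $U(\mathfrak h)=\mathbb C[\delta]\otimes U(\mathfrak h')$. The algebra $U(\mathfrak h')$ is spanned by words in the letters $e_{k,j}$.

Consider the direct sum
$$R'=\bigoplus_K\Bigl(\bigoplus_{m\ge1}(\operatorname{ad}d)^mR_K^+\ \oplus\ \bigoplus_{m\ge0}(\operatorname{ad}d)^mR_K^-\Bigr).$$
The map $\xi$ is injective on it. To see this, take a combination killed by $\xi$, and consider the lowest power of $v$ to which one of its terms contributes. The symmetric part of that coefficient shows that the term from $R^-$ vanishes. The term from $R^+$ then vanishes too.

So $R'$ embeds in $\mathfrak r_{\mathfrak q}$ and has Hilbert series $(1+x^2)\mathsf S/(1-x^2)$. Since $v$ divides $\xi(R')$, no element of $R'$ contains a word $e_{a,0}e_{b,0}$.

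Let $X=\{e_{k,0}:k\ge3\}$, and let $Y$ be the set of all other letters. Order the words of a given weight by the following criteria, in turn:

1. the number of letters $e_{1,j}$;
2. the length;
3. the number of letters from $Y$;
4. lexicographic order, with the letters of $X$ before those of $Y$.

This order is compatible with concatenation. Call the smallest word of a relation its leading word.

A lift to $\mathfrak r$ of a nonzero homogeneous element of $R'$ has a leading word $e_{a,0}e_{b,j}$ with $a,b\ge3$ and $j\ge1$. By Gaussian elimination, the number of such leading words in each weight is the dimension of $R'$ in that weight. For $k\ge3$, the relation $(\operatorname{ad}d)^m[e_k,e_1]$ has leading word $e_{k,0}e_{1,m}$.

Together these give a set $\mathcal L\subset XY$ of leading words with generating function
$$\mathcal L(x)=\frac{x\mathsf O+(1+x^2)\mathsf S}{1-x^2}.$$
The words with no subword in $\mathcal L$ span $U(\mathfrak h')$. Since $X$ and $Y$ are disjoint, two occurrences of words from $\mathcal L$ cannot overlap. The letters have generating function $(x+\mathsf O)/(1-x^2)$. Inclusion–exclusion therefore gives
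$$\sum_k\dim U(\mathfrak h)_k\,x^k\le\frac1{1-x-x^2-\mathsf O+x\mathsf O+(1+x^2)\mathsf S}.$$
Multiplying by $\mathsf M$ gives $1/(p-x^{12}+x^{14})$. Omitting $e_1$ throughout gives the bound for $\bar{\mathfrak h}$.

In weight $12$, the unused relation in $R_{12}^+$ has its leading word in $XX$. This lowers each bound by one, to the conjectured value.

### Lower bounds

By (2.3), the bracket $\{\,,\}$ on $\ker\partial$ is the negative of the ordinary commutator. Also by (2.3), the elements $D_\delta^jy_1$ lie in $\mathfrak h'\cap\ker\partial$. By (2.4),
$$D_\delta^jy_1\equiv2^j(\operatorname{ad}y_2)^jy_1$$
modulo words containing $y_1$ at least twice. So these elements freely generate a free Lie algebra. Hence the Hilbert series of $U(\mathfrak h)$ is at least
$$\frac1{1-x^2}\cdot\frac1{1-x/(1-x^2)}=\frac1{1-x-x^2}.$$

Modulo $y_1$, the elements $y_2$ and $D_{\sigma_k}y_2$ ($k\ge3$ odd) lie in $\bar{\mathfrak h}$ and are killed by $\partial$. By (6.2), the lexicographically largest words in their lowest-depth parts are $y_2$ and $y_ky_2$. None of these words is a prefix of another, so the elements freely generate a free Lie algebra. Hence the Hilbert series of $U(\bar{\mathfrak h})$ is at least $1/(1-x^2-x^2\mathsf O)$. ∎
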